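\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Nm}{\operatorname{Nm}}

\title{Dense cyclic lattice packings in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sublattice of $\Z^N$ is cyclic if it is preserved by the cyclic shift of
coordinates, that is, if it is an ideal of $\Z[X]/(X^N-1)$. We show that every
dimension $N$ has a cyclic lattice with sphere packing density
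$$
\gg N^2\,2^{-N}.
$$
Thus cyclic lattices are asymptotically good in all dimensions, and they attain
the order of Klartag's bound for unrestricted lattices. The same holds for
ideals of $\Z[X]/(X^N+1)$. The proof rests on a mean-value inequality for
modules of rank one over the group ring, uniform in the factorization of $N$.
\end{abstract}

\section{Introduction}

Give $\Z[X]/(X^N\mp1)$ the Euclidean norm on coefficient vectors. Write
$\Delta_N^{\mathrm{cyc}}$ for the supremum of the packing densities of the
ideals of finite index in $\Z[X]/(X^N-1)$, and define
$\Delta_N^{\mathrm{neg}}$ in the same way from $\Z[X]/(X^N+1)$. Whether cyclic
codes are asymptotically good is an old open problem \cite{MW}. Its Euclidean
counterpart asks whether $\Delta_N^{\mathrm{cyc}}\ge e^{-O(N)}$, and more
precisely whether cyclic lattices reach the Minkowski--Hlawka density $2^{-N}$.
We answer both Euclidean questions affirmatively for all large $N$.

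\subsection{Previous results}

The following work is closest to ours.

\begin{enumerate}
\item
Cyclic lattices entered cryptography through Micciancio \cite{Micciancio}.
Their geometry was studied by Fukshansky--Sun \cite{FS} and Fukshansky--Kogan
\cite{FK}, and their packing density by Pinto--Alves \cite{PA}. Craig's
lattices \cite[Ch.~8, \S6]{CS} are ideals of rank $p-1$ in $\Z[X]/(X^p-1)$,
with $p$ prime. They give density $\exp(-O(p\log\log p))$. For codes, the
factorization of the length matters. Berman \cite{Berman} showed that
semisimple cyclic codes over a fixed field are asymptotically bad when their
lengths are composed of finitely many fixed primes.

\item
Several constructions use modules of rank at least two. Gaborit--Z\'emor
\cite{GZ} obtained density $\gg N2^{-N}$ from double circulant codes, and
Venkatesh \cite{Venkatesh} obtained $\gg N\log\log N\,2^{-N}$ from cyclotomic
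modules of rank two. Both results hold in special dimensions.

\item
In rank one, Gargava--Viazovska \cite{GV} proved an asymptotic mean-value
formula for ideal lattices of $\Q(\zeta_n)$, using Hecke's integration formula
and subconvexity. It gives density $(1+o(1))n2^{-\varphi(n)}$ in dimension
$\varphi(n)$. For prime $n$, adjoining a line gives cyclic lattices that meet
the Minkowski--Hlawka bound. For general $n$, the field $\Q(\zeta_n)$ is only
one of many components of $\Q[X]/(X^n-1)$, and it may account for a vanishing
fraction of the dimension.

\item
Klartag \cite{Klartag} proved the bound $\gg N^22^{-N}$ for unrestricted
lattices by a stochastic evolution of ellipsoids. A further factor
$\log\log N$ was obtained by Abuya--Gargava--Zhao \cite{AGZ} in infinitely many
dimensions, and by Gargava--Gr\"obner--Simkin \cite{GGS} in all large
dimensions. The last two papers use modules whose rank tends to infinity, so
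they do not produce cyclic lattices.
\end{enumerate}

We know of no earlier bound $\Delta_N^{\mathrm{cyc}}\ge e^{-O(N)}$ valid for
all $N$.

\subsection{Main theorem}

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for every $N\ge1$,
$$
\Delta_N^{\mathrm{cyc}}\ge cN^2\,2^{-N}
\qquad\text{and}\qquad
\Delta_N^{\mathrm{neg}}\ge cN^2\,2^{-N}.
$$
\end{theorem}

These bounds are within a factor $O(\log\log N)$ of the bound of \cite{GGS}
for unrestricted lattices. The proof is probabilistic and does not give an
explicit value of $c$.

\subsection{Proof strategy}

The algebra $\Q[X]/(X^n-1)$ is the product of the fields $\Q(\zeta_d)$ with
$d\mid n$. We twist $\Z[X]/(X^n-1)$ by a random idele class in each field, and
sort lattice vectors by the set $S$ of components in which they are nonzero.
Following \cite{GGS}, we measure the cost of a support $S$ by cyclotomic
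resultants, compare it with a ball volume through tensorization of entropy, and
rescale the components by a potential of mean zero.

In \cite{GGS} the components are chosen so that every proper support has a
negative exponent, which a large module rank then amplifies. Here the
components are prescribed and the rank is one. This causes three difficulties.

First, when $n$ is even, some proper supports are critical, and no rescaling
suppresses all of them. We prove a stability estimate, according to which every
support pays for its distance from an explicit family of critical supports.
This makes the sum over all supports bounded independently of $n$.

Second, Siegel's formula fails in rank one. Each component contributes an error
term, and these terms are coupled at the primes dividing $n$. We expose the
$p$-adic components in increasing order of $d$ and bound each conditional
error. The same stability estimate absorbs the product of the errors. The
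result is Proposition~\ref{prop:mean}.

Third, only about $n/2$ invariant quadratic forms are available for Klartag's
process, so fluctuations of the trace are no longer negligible. We run the
process on perturbations of trace zero, and we bound its contacts by convex
comparison with a Gaussian. This requires mean values only for ellipsoids.

\subsection{An example with critical supports}

Let $n$ be even and let $L\subset\R^n$ be a shift-invariant lattice of covolume
one. Let $L_+$ and $L_-$ be the sublattices on which the shift by $n/2$ acts as
$1$ and $-1$. The group $L/(L_+\oplus L_-)$ embeds in $\frac12L_+/L_+$, so
$$
\covol(L_+)\covol(L_-)\le2^{n/2}.
$$
At the Minkowski--Hlawka radius $\sqrt{n/(2\pi e)}$, a ball of dimension $n/2$
has volume of order $n^{-1/2}2^{n/4}$. Hence the volume estimate for the number
of short vectors is subexponential in both halves only if both covolumes are
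$2^{n/4+o(n)}$. An exponential loss in either half cannot be recovered by
rescaling. When $n$ is a power of two, this situation recurs at every dyadic
scale.

An odd prime $n=p$ behaves differently. The constant vectors and the vectors of
sum zero in $\Z^p$ both form lattices of covolume $\sqrt p$. The first is
critical, while the second has a factor of order $\sqrt p$ to spare. A small
rescaling shares this margin between them.

\section{The group ring and Haar averaging}

We fix the notation for supports and then define the random lattice. Throughout,
$n=2^km$ with $m$ odd, and
$$
\kappa=\frac1{100},\qquad \eta=\frac1{1000},\qquad R=\sqrt{\frac n{2\pi e}}.
$$
Constants $C$ and implied constants are absolute unless a subscript is shown.
For fixed $C$ and every $\varepsilon>0$ we have
\begin{equation}\label{eq:euler}
\prod_{p\mid n}(1+Cp^{-1/2})\ll_\varepsilon m^\varepsilon .
\end{equation}

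\subsection{Components, supports and resultants}

Put $A=\Z[X]/(X^n-1)$, $V=A\otimes\R$ and $\mathcal N=\{d:d\mid n\}$. The
coefficient norm satisfies
$$
\|x\|^2=\frac1n\sum_{\zeta^n=1}|x(\zeta)|^2.
$$
Thus $V$ is the orthogonal sum of the algebras $V_d=K_d\otimes\R$, where
$K_d=\Q(\zeta_d)$ and $d\in\mathcal N$. Each $V_d$ is in turn an orthogonal sum
of copies of $\R$ or $\mathbb C$, which we call the Fourier coordinates. For
$y\in V$ let $y_d$ be its component in $V_d$, and let $\Nm(y_d)$ be the product
of $|y(\zeta)|$ over the roots of unity $\zeta$ of order $d$.

The support of $x$ is $\supp(x)=\{d:x_d\ne0\}$. For $S\subseteq\mathcal N$ put
$$
V_S=\bigoplus_{d\in S}V_d,\qquad A_S=A\cap V_S,\qquad
s_S=\dim V_S=\sum_{d\in S}\varphi(d),
$$
and write $s(x)=s_{\supp(x)}$. The orbit of $x\ne0$ under multiplication by $X$
has size $M=\operatorname{lcm}(\supp(x))$. Since
$\sum_{d\mid M}\varphi(d)=M$,
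\begin{equation}\label{eq:orbit}
\text{the orbit of $x$ has at least $s(x)$ elements.}
\end{equation}

By Apostol's formula \cite{ApostolRes}, for $d<d'$ we have
\begin{equation}\label{eq:apostol}
|\Res(\Phi_d,\Phi_{d'})|=
\begin{cases}
p^{\varphi(d)}&\text{if $d'/d$ is a power of a prime $p$},\\
1&\text{otherwise}.
\end{cases}
\end{equation}
Define
$$
W(S)=\sum_{d\in S}\ \sum_{d'\in\mathcal N\setminus S}
\log|\Res(\Phi_d,\Phi_{d'})|.
$$

\begin{lemma}\label{lem:covol}
The ideal $A_S$ is generated by $\prod_{d\in\mathcal N\setminus S}\Phi_d$, and
its covolume in $V_S$ is $e^{W(S)/2}$.
\end{lemma}

\begin{proof}
Write $X^n-1=FG$ with $F=\prod_{d\in S}\Phi_d$. An integer polynomial vanishes
at the roots of $G$ exactly when it is divisible by $G$. Hence $A_S=GA$, and
likewise $A_{\mathcal N\setminus S}=FA$. These are primitive sublattices of
$\Z^n$ and orthogonal complements of each other, so their covolumes are equal.
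The product of the covolumes is $[A:FA+GA]=|\Res(F,G)|=e^{W(S)}$.
\end{proof}

\subsection{A random module of rank one}

Let $\psi_d$ be the density of a sum of $\varphi(d)+2$ independent uniform
variables on $[0,d^{-4}]$. It is supported in $[0,3d^{-3}]$. Independently for
each $d\mid n$, choose an idele class $t_d$ of $K_d$ whose law is proportional
to $\psi_d(\log|t_d|)$ times Haar measure. Here $|t_d|$ is the idele norm.
Write $t_\infty$ and $t_f$ for the infinite and finite parts of $t=(t_d)_d$,
and set
$$
L=\{t_\infty x:\ x\in A\otimes\Q,\ \ t_fx\in A\otimes\widehat\Z\}.
$$
This is a full lattice in $V$ and an $A$-module. It depends only on the classes
$t_d$, and
\begin{equation}\label{eq:randomcovol}
\covol(L\cap V_S)=e^{W(S)/2}\prod_{d\in S}|t_d|\ll e^{W(S)/2}.
\end{equation}

For ideals $\mathfrak a$ of $\mathcal O_d=\Z[\zeta_d]$, put
$$
D_d(\xi)=\sum_{(\mathfrak a,n)=1}(\Nm\mathfrak a)^{-\xi},\qquad
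\omega_d(Y)=\frac1{\rho_dY}\sum_{(\mathfrak a,n)=1}
\psi_d\Bigl(\log\frac Y{\Nm\mathfrak a}\Bigr),
$$
where $\rho_d$ is the residue of $D_d$ at $\xi=1$. For
$z\in\prod_{p\mid n}K_d\otimes\Q_p$ write
$|z|_n=\prod_{\mathfrak p\mid n}|z|_{\mathfrak p}$, where a uniformizer at
$\mathfrak p$ has absolute value $1/\Nm\mathfrak p$.

\subsection{The mean for a prescribed support}

The next identity is a form of Hecke's integration formula, which is also the
basis of the mean-value theorem in \cite{GV}.

\begin{lemma}\label{lem:unfold}
Let $S\ne\varnothing$ and let $z$ be Haar distributed in the compact group
$\prod_{p\mid n}A_S\otimes\Z_p$. For every Borel function $f\ge0$ on $V_S$,
$$
\E\sum_{\substack{x\in L\\ \supp(x)=S}}f(x)
=e^{-W(S)/2}\int_{V_S}f(y)\,
\E_z\prod_{d\in S}\omega_d\bigl(\Nm(y_d)|z_d|_n\bigr)\,dy.
$$
\end{lemma}

\begin{proof}
Let $K_{d,\Sigma}$ be the product of the completions of $K_d$ at the places
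dividing $n\infty$. Give it the additive Haar measure $du$ for which
$\mathcal O_d[1/n]$ has covolume one. On the ideles take the product of
$du/|u|_\Sigma$ with the multiplicative Haar measures at the other places that
give the local units mass one. By Tate's volume computation and the class
number formula \cite{Tate}, the idele classes with $0\le\log|t_d|\le1$ have
measure $\rho_d$.

The sum in the lemma runs over $\prod_{d\in S}K_d^\times$. Unfolding it gives
the following integral over ideles:
$$
\int f(t_\infty)\,\mathbf 1_{\{t_f\in A_S\otimes\widehat\Z\}}
\prod_{d\in S}\frac{\psi_d(\log|t_d|)}{\rho_d}\,d^\times t_d .
$$
For $p\nmid n$ we have
$A_S\otimes\Z_p=\bigoplus_{d\in S}\mathcal O_d\otimes\Z_p$. Integration over
these places is therefore a sum over integral ideals $\mathfrak a_d$ prime to
$n$, with $|t_d|=|u_d|_\Sigma/\Nm\mathfrak a_d$. It produces the factor
$\prod_d\omega_d(|u_d|_\Sigma)\,du_d$.

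Finally, $\prod_ddu_d$ gives $A_S[1/n]$ covolume one. It is thus the product of
$dy/\covol(A_S)$ with the Haar measure that gives
$\prod_{p\mid n}A_S\otimes\Z_p$ mass one. Apply Lemma~\ref{lem:covol}.
\end{proof}

\begin{lemma}\label{lem:ideals}
For all $\varepsilon>0$, $Y>0$ and $d\mid n$,
$$
\omega_d(Y)\le1+\bigl(C_\varepsilon(dm)^\varepsilon\bigr)^{\varphi(d)}Y^{-\eta}.
$$
\end{lemma}

\begin{proof}
This is proved in Appendix~\ref{app:ideals}.
\end{proof}

The components $z_d$ in Lemma~\ref{lem:unfold} are dependent. To handle them,
define for $d\in S$
$$
u_d=u_d(S)=\prod_{p\mid n}p^{\#\{l\ge1:\ dp^l\in\mathcal N\setminus S\}}.
$$

\begin{lemma}\label{lem:intensity}
For all $\varepsilon>0$, all nonempty $S$ and all Borel $f\ge0$,
$$
\E\sum_{\substack{x\in L\\ \supp(x)=S}}f(x)
\le e^{-W(S)/2}\int_{V_S}f(y)\prod_{d\in S}
\Bigl(1+\bigl(C_\varepsilon(dm)^\varepsilon u_d^\eta\bigr)^{\varphi(d)}
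\Nm(y_d)^{-\eta}\Bigr)dy.
$$
\end{lemma}

\begin{proof}
Fix $d\in S$ and put $S'=\{d'\in S:d'\ge d\}$. Given the components $z_{d'}$
with $d'<d$, the vector $z$ is uniform on a coset of
$\prod_{p\mid n}A_{S'}\otimes\Z_p$. By Lemma~\ref{lem:covol}, $z_d$ is then
uniform on a coset of the completion of the ideal
$$
\mathfrak c=\Bigl(\prod_{d'\in\mathcal N\setminus S'}\Phi_{d'}(\zeta_d)\Bigr)
\mathcal O_d .
$$
We compute its norm from \eqref{eq:apostol}. The indices $d'>d$ contribute
$u_d^{\varphi(d)}$. For $p\mid d$, the indices $d/p^l$ contribute
$p^{\varphi(d)/(p-1)}$ in total. Hence
$$
\Nm\mathfrak c=\Bigl(u_d\prod_{p\mid d}p^{1/(p-1)}\Bigr)^{\varphi(d)}.
$$

On any coset of $\mathfrak p^j$, the mean of $|\cdot|_{\mathfrak p}^{-\eta}$ is
at most
$$
(\Nm\mathfrak p)^{j\eta}\bigl(1-(\Nm\mathfrak p)^{-1/2}\bigr)^{-1}.
$$
On $\mathfrak p^j$ itself this follows by summing a geometric series. On any
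other coset the absolute value is constant and exceeds
$(\Nm\mathfrak p)^{-j}$. At most $\varphi(d)$ primes lie above each $p$, so
\eqref{eq:euler} gives
$$
\E\bigl[\,|z_d|_n^{-\eta}\bigm|z_{d'},\ d'<d\,\bigr]
\le\bigl(C_\varepsilon m^\varepsilon u_d^\eta\bigr)^{\varphi(d)}.
$$
Insert Lemma~\ref{lem:ideals} into Lemma~\ref{lem:unfold} and integrate out the
$z_d$, starting with the largest $d$. Renaming $\varepsilon$ gives the claim.
\end{proof}

\section{Controlling all supports}\label{sec:supports}

A ball of radius $R$ in $V_S$ has volume roughly $(n/s_S)^{s_S/2}$. We compare
this with the covolume $e^{W(S)/2}$. The reduction to one prime at a time, and
the use of a potential, follow \cite[\S3]{GGS}. What we need in addition is a
quantitative description of the nearly critical supports.

\subsection{Reduction to prime powers}

Suppose that $p^a$ exactly divides $n$. Give $i\in\{0,\dots,a\}$ the weight
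$c_i=\varphi(p^i)$, and give a pair $i<i'$ the weight $c_i\log p$. For
$U\subseteq\{0,\dots,a\}$, let $w_p(U)$ be the total weight of the pairs with
exactly one member in $U$, and put
$$
c(U)=\sum_{i\in U}c_i,\qquad g_p(U)=c(U)\log\frac{p^a}{c(U)},\qquad
g_p(\varnothing)=0.
$$
For $b\mid n/p^a$ define the fiber $S_{p,b}=\{i:p^ib\in S\}$. By
\eqref{eq:apostol},
$$
W(S)=\sum_{p\mid n}\ \sum_{b\mid n/p^a}\varphi(b)\,w_p(S_{p,b}).
$$
Let $W_{\mathrm{odd}}(S)$ be the part of this sum with $p$ odd.

The probability measure $\varphi(d)/n$ on $\mathcal N$ is a product over the
primes. For a product measure, the entropy $\E f\log f-\E f\log\E f$ is at most
the sum of the expected entropies in the separate coordinates
\cite[Theorem~4.10]{BLM}. For $f=\mathbf 1_S$ this reads
\begin{equation}\label{eq:entropy}
s_S\log\frac n{s_S}\le
\sum_{p\mid n}\ \sum_{b\mid n/p^a}\varphi(b)\,g_p(S_{p,b}).
\end{equation}

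For nonempty $U$, write $j=\max U$ and $U'=\{0,\dots,j-1\}\setminus U$. Let
$w'$ be the part of $w_p(U)$ coming from pairs inside $\{0,\dots,j-1\}$. Then
$c(U)+c(U')=p^j$ and
\begin{align}
w_p(U)&=c(U)(a-j)\log p+c(U')\log p+w',\label{eq:cut}\\
w_p(U)-g_p(U)&=c(U')\log p+w'-c(U)\log\frac{p^j}{c(U)}.\label{eq:gap}
\end{align}

\subsection{A potential at the odd primes}

For odd $p$ put
$$
\mu=p^{-a}\sum_{i=0}^ac_i(a-i)=\sum_{l=1}^ap^{-l}<\frac12,
\qquad
\nu_p(i)=\kappa(a-i-\mu)\log p .
$$
Write $\nu_p[U]=\sum_{i\in U}c_i\nu_p(i)$. This vanishes for
$U=\{0,\dots,a\}$.

\begin{lemma}\label{lem:odd}
For odd $p$ and every $U$, we have $w_p(U)\ge g_p(U)$ and
$$
w_p(U)-g_p(U)+2\nu_p[U]\ge\kappa\,w_p(U).
$$
\end{lemma}

\begin{proof}
Assume $U\ne\varnothing$. Write $w_p(U)=w_1+w_2$, where $w_1$ is the first term
in \eqref{eq:cut}. Since $c(U)\log(p^j/c(U))\le c(U')$, equation
\eqref{eq:gap} gives
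$$
w_p(U)-g_p(U)\ge\Bigl(1-\frac1{\log3}\Bigr)w_2\ge\frac{w_2}{12}.
$$
If $j<a$, then $a-i-\mu\ge(a-j)/2$ for all $i\in U$. Hence
$2\nu_p[U]\ge\kappa w_1$, and we are done.

If $j=a$, then $w_1=0$ and
$$
-\nu_p[U]=\nu_p[U']\le\kappa\sum_{i\in U'}\ \sum_{i'>i}c_i\log p .
$$
In the double sum, the pairs with $i'\in U$ contribute at most $w_2$. Since
$\sum_{i<i'}c_i\le c_{i'}$, the pairs with $i'\in U'$ contribute at most
$c(U')\log p\le w_2$. Thus $2\nu_p[U]\ge-4\kappa w_2$, and
$1/12-4\kappa\ge\kappa$.
\end{proof}

\subsection{Stability at the prime two}

For $p=2$ we have $a=k$, and we allow $k=0$. The critical subsets are
$$
\mathcal T=\{\varnothing\}\cup\bigl\{\{0,\dots,j\}:0\le j\le k\bigr\}
\cup\bigl\{\{j\}:0\le j\le k\bigr\}.
$$
For $i\in U$ let $h_i(U)=\#\{i'\in U':i'>i\}$. Put
$$
r(U)=\min_{T\in\mathcal T}c(U\triangle T),\qquad
h(U)=\sum_{i\in U}c_ih_i(U).
$$

\begin{lemma}\label{lem:two}
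For $p=2$ and every $U$, we have $w_p(U)-g_p(U)\ge\frac18(r(U)+h(U))$.
\end{lemma}

\begin{proof}
Both sides vanish if $U\subseteq\{0\}$. Otherwise put
$x=c(U')/2^j\in[0,\frac12]$. By \eqref{eq:gap}, the left side is $w'-2^jf(x)$,
where
$$
f(x)=-x\log2-(1-x)\log(1-x).
$$
The function $f$ is concave and vanishes at $0$ and $\frac12$. Its derivatives
there are $1-\log2$ and $1-2\log2$. Hence $2^jf(x)\le0.4\,\beta$, where
$$
\beta=2^j\min\{x,\tfrac12-x\}=\min\{c(U'),\,c(U\setminus\{j\})\}\ge r(U).
$$
The sets $U'$ and $U\setminus\{j\}$ partition $\{0,\dots,j-1\}$. Pairing $j-1$
with each member of the part that does not contain it shows that
$w'\ge\beta\log2$. Also $w'\ge h(U)\log2$ by definition. Therefore
$$
w'-2^jf(x)\ge0.4\,w'\ge0.4\log2\cdot\max\{r(U),h(U)\},
$$
which implies the claim.
\end{proof}

\subsection{The defect of a support}

For $d\mid n$ define
$$
v_d=\sum_{p\mid m}\nu_p(\operatorname{ord}_pd).
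$$
Then
\begin{equation}\label{eq:potential}
v_d\le\kappa\log m,\qquad
\sum_{b\mid m}\varphi(2^ib)\,v_{2^ib}=0\quad(0\le i\le k).
\end{equation}
For $b\mid m$ write $U_b=\{i:2^ib\in S\}$. From now on $c_i$ and $c(\cdot)$
refer to the prime $2$. Define the defect and the weight of $S$ by
$$
B(S)=W_{\mathrm{odd}}(S)+\sum_{b\mid m}\varphi(b)\bigl(r(U_b)+h(U_b)\bigr),
\qquad H_S=e^{-B(S)/400}.
$$
Summing Lemmas~\ref{lem:odd} and~\ref{lem:two} over the fibers and using
\eqref{eq:entropy}, we obtain
\begin{equation}\label{eq:exponent}
\mathscr E(S):=\frac{W(S)}2+\sum_{d\in S}\varphi(d)v_d
-\frac{s_S}2\log\frac n{s_S}\ \ge\ \frac{B(S)}{200}.
\end{equation}

The odd part of the defect also controls how much the fibers $U_b$ differ:
\begin{equation}\label{eq:fibers}
\frac1m\sum_{b,b'\mid m}\varphi(b)\varphi(b')\,c(U_b\triangle U_{b'})
\le2W_{\mathrm{odd}}(S).
\end{equation}
Indeed, let $E_i=\{b\mid m:2^ib\in S\}$ and
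$\pi_i=\frac1m\sum_{b\in E_i}\varphi(b)$. The left side equals
$2\sum_ic_im\pi_i(1-\pi_i)$. Let $W^{(m)}$ denote $W$ with $m$ in place of $n$.
By \eqref{eq:entropy} for $m$ and the first assertion of Lemma~\ref{lem:odd},
$$
m\pi_i(1-\pi_i)\le m\pi_i\log(1/\pi_i)\le W^{(m)}(E_i).
$$
Since $\sum_ic_iW^{(m)}(E_i)=W_{\mathrm{odd}}(S)$, this proves
\eqref{eq:fibers}.

\begin{lemma}[Summability]\label{lem:sum}
We have
$$
\sum_{\varnothing\ne S\subseteq\mathcal N}
H_S\Bigl(s_S^{-1/2}+\frac{s_S}n\Bigr)\ll1.
$$
\end{lemma}

\begin{proof}
For $T\in\mathcal T$ put $S(T)=\{2^ib:i\in T,\ b\mid m\}$, so that
$s_{S(T)}=mc(T)$. Choose $b'\mid m$ with probability $\varphi(b')/m$, and let
$T\in\mathcal T$ be nearest to $U_{b'}$. By \eqref{eq:fibers} and the triangle
inequality, the expected value of $s_{S\triangle S(T)}$ is at most $2B(S)$.
Thus every $S$ can be written as $S(T)\triangle J$ with $s_J\le2B(S)$. For
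nonempty $S$ we then have
$$
1+mc(T)\le2s_S(1+s_J),\qquad s_S\le(1+mc(T))(1+s_J).
$$
The sum in the lemma is therefore
$$
\ll\sum_{T\in\mathcal T}\Bigl((1+mc(T))^{-1/2}+\frac{1+mc(T)}n\Bigr)
\sum_{J\subseteq\mathcal N}(1+s_J)e^{-s_J/800}.
$$
The numbers $c(T)$ lie in $\{0,1,2,4,\dots,2^k\}$, and each value occurs at
most twice. So the first sum is bounded. The second is
$\ll\prod_{d\ge1}(1+e^{-\varphi(d)/1000})$, which is finite because
$\varphi(d)\ge\sqrt{d/2}$.
\end{proof}

The next lemma lets the defect absorb the error terms in
Lemma~\ref{lem:intensity}.

\begin{lemma}\label{lem:conductors}
For every nonempty $S$ there are numbers $Y_d\ge1$, $d\in S$, such that
$$
\frac{u_de^{v_d}\sqrt{s_S}}n\le(dm)^{-1/5}Y_d,
\qquad
\sum_{d\in S}\varphi(d)\log Y_d\le2B(S).
$$
\end{lemma}

\begin{proof}
Write $s=s_S$ and $d=2^ib$ with $b\mid m$. Put $j=\max U_b$ and
$\sigma_b=2^jm$. If $u_d'$ is the odd part of $u_d$, then
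$u_d=u_d'\,2^{h_i(U_b)}2^{k-j}$. Set
$$
Y_d=u_d'\,2^{h_i(U_b)}\max\{1,s/\sigma_b\}^{1/2}.
$$
Then $u_d\sqrt s/n\le Y_d\sigma_b^{-1/2}$. Since $\sigma_b\ge\max\{d,m\}$ and
$e^{v_d}\le m^{1/100}$, the first assertion follows.

In $\sum_d\varphi(d)\log Y_d$, the factors $u_d'$ contribute at most
$W_{\mathrm{odd}}(S)$, and the powers of two contribute at most
$\sum_b\varphi(b)h(U_b)$. For the last factor, use $\sigma_b\ge mc(U_b)$ to get
$$
c(U_b)\log\max\{1,s/\sigma_b\}\le\Bigl|\frac sm-c(U_b)\Bigr|
\le\frac1m\sum_{b'\mid m}\varphi(b')\,c(U_b\triangle U_{b'}).
$$
By \eqref{eq:fibers}, this factor contributes at most $W_{\mathrm{odd}}(S)$.
\end{proof}

\subsection{The mean-value inequality}

Let $\Lambda$ be obtained from $L$ by multiplying each $V_d$ by $e^{v_d}$. It
is again an $A$-module.

\begin{proposition}\label{prop:mean}
Let $g$ multiply each Fourier coordinate by a real number in $[\frac12,2]$. For
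every nonempty $S$, with $s=s_S$, and every $\lambda>0$,
$$
\E\,\#\{x\in\Lambda:\supp(x)=S,\ \|gx\|^2\le\lambda R^2\}
\ll\frac{H_S}{\sqrt s}\cdot
\frac{\max\{\lambda^{s/2},\lambda^{s/4}\}}{\det(g|_{V_S})}.
$$
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:intensity} with $\varepsilon=\eta/10$, and change
variables by $g$ and by the factors $e^{v_d}$. The expectation is at most
$$
\frac{\exp\bigl(-W(S)/2-\sum_{d\in S}\varphi(d)v_d\bigr)}{\det(g|_{V_S})}
\int_{\|y\|\le\sqrt\lambda R}P(y)\,dy,
$$
where the integral is over $V_S$ and
$$
P(y)=\prod_{d\in S}\Bigl(1+
\bigl(C(dm)^{\eta/10}(u_de^{v_d})^\eta\bigr)^{\varphi(d)}\Nm(y_d)^{-\eta}\Bigr).
$$

Let $\gamma$ be a standard Gaussian vector in $V_S$ and put
$\hat\gamma=\gamma/\|\gamma\|$. The Fourier coordinates of $\gamma$ are
independent, and each $|\gamma(\zeta)|/\sqrt n$ is the modulus of a standard
real or complex Gaussian. Hence
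$\E\Nm(\gamma_d)^{-\eta}\le(Cn^{-\eta/2})^{\varphi(d)}$. Moreover $\|\gamma\|$
is independent of $\hat\gamma$, and $\E\|\gamma\|^{-x}\ge s^{-x/2}$ for
$x\ge0$ by Jensen's inequality. It follows that, for every $J\subseteq S$,
$$
\E\prod_{d\in J}\Nm(\hat\gamma_d)^{-\eta}
\le\prod_{d\in J}\bigl(C(s/n)^{\eta/2}\bigr)^{\varphi(d)}.
$$
Expand the product defining $P$, and use $R\asymp\sqrt n$ and
Lemma~\ref{lem:conductors}. For $\varrho>0$ this gives
\begin{align*}
\E P(\varrho R\hat\gamma)
&\le\prod_{d\in S}\Bigl(1+
\bigl(Cd^{-\eta/10}Y_d^\eta\varrho^{-\eta}\bigr)^{\varphi(d)}\Bigr)\\
&\le\max\{1,\varrho^{-\eta s}\}\,e^{2\eta B(S)}
\prod_{d\ge1}\Bigl(1+(Cd^{-\eta/10})^{\varphi(d)}\Bigr).
\end{align*}
The infinite product converges to an absolute constant.

By Stirling's formula, the ball of radius $R$ in $V_S$ has volume at most
$(\pi s)^{-1/2}(n/s)^{s/2}$. Also
$$
\int_0^{\sqrt\lambda}s\varrho^{s-1}\max\{1,\varrho^{-\eta s}\}\,d\varrho
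\ll\max\{\lambda^{s/2},\lambda^{s/4}\}.
$$
Integration in polar coordinates now gives the stated bound with
$\exp(-\mathscr E(S)+2\eta B(S))$ in place of $H_S$. By \eqref{eq:exponent},
this is at most $H_S$.
\end{proof}

\section{The stochastic deformation}

We treat the two rings together. In the cyclic case take $n=N$ and
$\Omega=\mathcal N$. In the other case take $n=2N$ and
$\Omega=\{2^kb:b\mid m\}$. Then $A_\Omega=(1-X^N)A$, and multiplication by
$1-X^N$ identifies $\Z[X]/(X^N+1)$ with $A_\Omega$ as an $A$-module,
multiplying lengths by $\sqrt2$.

In both cases $\dim V_\Omega=N$ and $\covol(A_\Omega)=(n/N)^{N/2}$. Put
$\Lambda_\Omega=\Lambda\cap V_\Omega$. By \eqref{eq:randomcovol},
\eqref{eq:potential} and Stirling's formula,
\begin{equation}\label{eq:initial}
\frac{\vol\{y\in V_\Omega:\|y\|<R\}}{\covol(\Lambda_\Omega)}\gg N^{-1/2}.
\end{equation}
We will enlarge this ball by a factor of order $N^{5/2}$ in volume. We assume
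that $N$ is large.

\subsection{A random walk in a polytope}

The following lemma uses Klartag's contact-preserving process \cite{Klartag}.
The convex comparison in its proof is a standard device that goes back to
Maurey; see \cite{EL}. We write $x^+=\max\{x,0\}$.

\begin{lemma}\label{lem:walk}
Let $\ell_1,\dots,\ell_M$ be affine functions on a Euclidean space $E$, and
suppose that $\mathcal P=\{a:\ell_i(a)\ge0\text{ for all }i\}$ contains $0$.
Let $Z_t$ be standard Brownian motion in $E$. For every $t_*>0$ there is
$a\in\mathcal P$ with
$$
\|a\|^2\ge t_*\dim E-\int_0^{t_*}\sum_{i=1}^M\E\,(1-\ell_i(Z_t))^+\,dt.
$$
\end{lemma}

\begin{proof}
For $a\in\mathcal P$, let $F(a)$ be the common kernel of the linear parts of
those $\ell_i$ that vanish at $a$. Start at $a_0=0$ and follow the increments
of $Z$, projected onto $F(0)$, until a further $\ell_i$ vanishes. Then update
the subspace and continue. The set of vanishing functions grows at each update,
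so there are at most $M$ updates. We obtain a process
$$
a_t=\int_0^t\Pi_u\,dZ_u\in\mathcal P,
$$
where $\Pi_u$ is the orthogonal projection onto $F(a_u)$. It\^o's isometry
gives $\E\|a_{t_*}\|^2=\int_0^{t_*}\E\dim F(a_t)\,dt$. Moreover
$$
\dim F(a_t)\ge\dim E-\sum_i(1-\ell_i(a_t))^+.
$$
The operators $2\Pi_u-\mathrm{Id}$ are orthogonal. By L\'evy's
characterization, $Z_t'=\int_0^t(2\Pi_u-\mathrm{Id})\,dZ_u$ is a standard
Brownian motion. Since $a_t=(Z_t+Z_t')/2$, convexity gives
$\E(1-\ell_i(a_t))^+\le\E(1-\ell_i(Z_t))^+$. Some value of $a_{t_*}$ therefore
satisfies the claim.
\end{proof}

\subsection{Counting contacts}

The space $V_\Omega$ has at most two real Fourier coordinates. Let $q$ be the
number of complex ones, so that $N/2-1\le q\le N/2$. Write
$x^{(1)},\dots,x^{(q)}$ for the orthogonal projections of $x$ onto them. Put
$$
E=\Bigl\{a\in\R^q:\sum_ja_j=0\Bigr\},\qquad
Q_a(x)=\|x\|^2+\sum_{j=1}^qa_j\|x^{(j)}\|^2 .
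$$
Every $Q_a$ is shift-invariant. As in \cite{Venkatesh,AGZ}, a whole orbit of
lattice vectors can thus be counted once. Set
$$
t_*=\frac{5\log N}q,\qquad\theta=N^{-2/5}.
$$
With $Z_t$ a standard Brownian motion in $E$, independent of $\Lambda$, define
$$
\mathcal K(\Lambda)=\int_0^{t_*}\E_Z
\sum_{\substack{x\in\Lambda_\Omega\\0<\|x\|\le(1+\theta)R}}
\Bigl(1+\frac1{s(x)}-\frac{Q_{Z_t}(x)}{R^2}\Bigr)^+dt .
$$

\begin{lemma}\label{lem:contacts}
We have $\E\,\mathcal K(\Lambda)\ll1$.
\end{lemma}

\begin{proof}
Put $\theta_1=N^{-1/10}$. For $t\le t_*$, the event $\|Z_t\|_\infty>\theta_1$
has probability at most $2q\exp(-\theta_1^2/(2t_*))\le\exp(-N^{3/4})$. Each
summand in $\mathcal K$ is at most $2+4\|Z_t\|_\infty$. By
Proposition~\ref{prop:mean} and Lemma~\ref{lem:sum}, the expected number of
summands is $\ll(1+\theta)^N\le\exp(N^{3/5})$. By the Cauchy--Schwarz
inequality, this event contributes $o(1)$.

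Now fix $a\in E$ with $\|a\|_\infty\le\theta_1$ and a nonempty
$S\subseteq\Omega$. Put $s=s_S$, and let $J\subseteq\{1,\dots,q\}$ index the
complex coordinates of $V_S$. We have
$$
\Bigl(1+\frac1s-\frac{Q_a(x)}{R^2}\Bigr)^+
=\int_0^{1+1/s}\mathbf 1_{\{Q_a(x)\le\lambda R^2\}}\,d\lambda,
\qquad
\int_0^{1+1/s}\max\{\lambda^{s/2},\lambda^{s/4}\}\,d\lambda\le\frac6s.
$$
By Proposition~\ref{prop:mean}, the vectors of support $S$ contribute on
average
$$
\ll H_Ss^{-3/2}\prod_{j\in J}(1+a_j)^{-1}
\le H_Ss^{-3/2}\exp\Bigl(-\sum_{j\in J}a_j+\beta\sum_{j\in J}a_j^2\Bigr),
$$
where $\beta=\frac12+\theta_1$.

We average the exponential over $a=Z_t$. Put $\alpha=|J|/q$ and
$t'=(1-\alpha)t$. If $J\ne\varnothing$, the covariance matrix of
$(Z_{t,j})_{j\in J}$ has eigenvalue $t'$ on the constant vectors and $t$ on
their orthogonal complement. The average is therefore
$$
(1-2\beta t)^{-(|J|-1)/2}(1-2\beta t')^{-1/2}
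\exp\Bigl(\frac{|J|t'}{2(1-2\beta t')}\Bigr)
\ll\exp\Bigl(\frac{qt}2(2\alpha-\alpha^2)\Bigr),
$$
because $qt_*(\theta_1+t_*)=o(1)$. The last bound also holds for
$J=\varnothing$.

Since $2\alpha-\alpha^2\le1$, its integral over $[0,t_*]$ is always at most
$2N^{5/2}/q\ll N^{3/2}$. If $s\le N/20$, then $\alpha\le1/10$ and the integral
is at most $t_*N^{1/2}\le1$. Thus
$$
\E\,\mathcal K(\Lambda)\ll
1+\sum_{S\ne\varnothing}H_S\bigl(s_S^{-3/2}+\mathbf 1_{\{s_S>N/20\}}\bigr),
$$
which is bounded by Lemma~\ref{lem:sum}.
\end{proof}

\subsection{Choosing the lattice}

\begin{lemma}\label{lem:select}
There are absolute constants $s_0$, $\lambda_0>0$ and $C_0$ such that some
realization of $\Lambda$ has the following properties.
\begin{enumerate}
\item Every $x\in\Lambda_\Omega$ with $s(x)\ge s_0$ satisfies $\|x\|>R$.
\item Every nonzero $x\in\Lambda_\Omega$ satisfies $\|x\|^2>\lambda_0R^2$.
\item $\mathcal K(\Lambda)\le C_0$.
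\end{enumerate}
\end{lemma}

\begin{proof}
We use Proposition~\ref{prop:mean} and Lemma~\ref{lem:sum}. By
\eqref{eq:orbit}, the expected number of orbits that violate the first property
is $\ll\sum_{s_S\ge s_0}H_Ss_S^{-3/2}\ll1/s_0$. For $\lambda_0<1$, the expected
number of vectors that violate the second is $\ll\lambda_0^{1/4}$. By
Lemma~\ref{lem:contacts} and Markov's inequality, the third fails with
probability $\ll1/C_0$. Choose the constants so that each failure has
probability less than $1/3$.
\end{proof}

\subsection{Proof of the main theorem}

Fix $\Lambda$ as in Lemma~\ref{lem:select}. We apply Lemma~\ref{lem:walk} to
two families of affine functions on $E$. The first consists of
$$
\ell_x(a)=s(x)\Bigl(\frac{Q_a(x)}{R^2}-1\Bigr),
$$
with one $x$ from each orbit in $\Lambda_\Omega$ that satisfies $s(x)\ge s_0$
and $\|x\|\le(1+\theta)R$. The second consists of the $2q$ functions
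$2(1\pm a_j/\theta)$. All of these are positive at $0$.

By \eqref{eq:orbit}, the first family contributes at most
$\mathcal K(\Lambda)$ to the integral in Lemma~\ref{lem:walk}. The second
contributes $o(1)$, since $\theta^2/t_*\asymp N^{1/5}/\log N$. We obtain
$a\in E$ with
$$
\|a\|_\infty\le\theta,\qquad
\|a\|^2\ge(q-1)t_*-O(1)=5\log N-O(1),
$$
and with $Q_a(x)\ge R^2$ whenever $x\in\Lambda_\Omega$ and $s(x)\ge s_0$. For
$\|x\|>(1+\theta)R$ the last inequality holds because
$(1-\theta)(1+\theta)^2\ge1$. Since $\sum_ja_j=0$,
\begin{equation}\label{eq:det}
\sum_{j=1}^q\log(1+a_j)\le-\Bigl(\frac12-\frac\theta3\Bigr)\|a\|^2
\le-\frac52\log N+O(1).
\end{equation}

It remains to deal with the vectors of small support. Let $\Pi$ be the
orthogonal projection onto the sum of the $V_d$ with $d\in\Omega$ and
$\varphi(d)<s_0$. Its rank is bounded by an absolute constant. Put
$$
Q(x)=Q_a(x)+\lambda_0^{-1}\|\Pi x\|^2 .
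$$
If $0<s(x)<s_0$, then $\Pi x=x$, and the second property in
Lemma~\ref{lem:select} gives $Q(x)\ge R^2$. So $Q\ge R^2$ on
$\Lambda_\Omega\setminus\{0\}$.

The volume of $\{Q_a<R^2\}$ is $\prod_j(1+a_j)^{-1}$ times that of the ball of
radius $R$. Passing from $Q_a$ to $Q$ costs a bounded factor. By
\eqref{eq:initial} and \eqref{eq:det},
$$
\frac{\vol\{y\in V_\Omega:Q(y)<R^2\}}{\covol(\Lambda_\Omega)}\gg N^2 .
$$

The form $Q$ is diagonal in the Fourier coordinates, so $Q(x)=\|gx\|^2$ for a
unit $g$ of the algebra $V_\Omega$. The lattice $g\Lambda_\Omega$ has minimum at
least $R$, and hence packing density $\gg N^22^{-N}$. By construction it has
the form $yI$, where $y\in V_\Omega^\times$ and $I$ is a finitely generated
$A$-submodule of full rank in $K_\Omega=\bigoplus_{d\in\Omega}K_d$.

Packing density is continuous and $K_\Omega^\times$ is dense in
$V_\Omega^\times$. We may therefore replace $y$ by an element of
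$K_\Omega^\times$ and lose at most a factor of two. Multiplying by a positive
integer then gives an $A$-submodule of finite index in $A_\Omega$ with the same
density. This is an ideal of $\Z[X]/(X^N-1)$ in the first case, and is similar
to an ideal of $\Z[X]/(X^N+1)$ in the second.

This proves Theorem~\ref{thm:main} for large $N$. For the remaining $N$, take
the unit ideal and decrease $c$. \qed

\appendix
\section{Counting ideals uniformly in the field}\label{app:ideals}

We prove Lemma~\ref{lem:ideals}. Write $\varphi=\varphi(d)$ and
$\widetilde\psi(\xi)=\int\psi_d(u)e^{-\xi u}\,du$. This function is entire. For
$\operatorname{Re}\xi\ge0$ and $\tau=\operatorname{Im}\xi$,
\begin{equation}\label{eq:psi}
|\widetilde\psi(\xi)|\le\min\{1,2d^4/|\tau|\}^{\varphi+2}.
\end{equation}
The factorization of the cyclotomic zeta function gives
$$
D_d(\xi)=\prod_{\chi\bmod d}L(\xi,\chi)
\prod_{\mathfrak p\mid n,\ \mathfrak p\nmid d}
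\bigl(1-(\Nm\mathfrak p)^{-\xi}\bigr).
$$
By \eqref{eq:euler}, for $\operatorname{Re}\xi\ge\frac12$ the second product
and its reciprocal have modulus at most $(C_\varepsilon m^\varepsilon)^\varphi$.

Every nonprincipal $\chi$ modulo $d$ satisfies
$|L(1,\chi)|\gg_\varepsilon d^{-\varepsilon}$. This is the classical bound for
complex characters together with Siegel's theorem for real ones
\cite[Ch.~11]{MV}. The principal character contributes the residue $\varphi/d$.
Hence
\begin{equation}\label{eq:residue}
\rho_d^{-1}\le\bigl(C_\varepsilon(dm)^\varepsilon\bigr)^\varphi .
\end{equation}

Next let $\xi=1-\eta+i\tau$. Uniformly for $0<x\le1$, the Hurwitz zeta function
satisfies
$$
|\zeta(\xi,x)-x^{-\xi}|\ll(1+|\tau|)^\eta,
$$
and the same bound holds for $1-\eta\le\operatorname{Re}\xi\le2$ and
$|\tau|\ge1$ \cite[Theorem~12.23]{ApostolBook}. Orthogonality of characters
gives
\begin{align*}
\frac1\varphi\sum_{\chi\bmod d}|L(\xi,\chi)|^2
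&=d^{-2+2\eta}\sum_{\substack{1\le l\le d\\(l,d)=1}}|\zeta(\xi,l/d)|^2\\
&\ll1+d^{-1+2\eta}(1+|\tau|)^{2\eta}\ll(1+|\tau|/d^4)^{2\eta}.
\end{align*}
By the inequality of arithmetic and geometric means,
\begin{equation}\label{eq:line}
|D_d(\xi)|\le\bigl(C_\varepsilon m^\varepsilon(1+|\tau|/d^4)^\eta\bigr)^\varphi .
\end{equation}

Mellin inversion gives
$$
\omega_d(Y)=\frac1{2\pi i\rho_d}\int_{\operatorname{Re}\xi=2}
\widetilde\psi(\xi)D_d(\xi)Y^{\xi-1}\,d\xi .
$$
In the strip $1-\eta\le\operatorname{Re}\xi\le2$ we have
$D_d(\xi)\ll_n|\tau|^{\eta\varphi}$ for $|\tau|\ge1$. So \eqref{eq:psi} allows
us to move the contour to $\operatorname{Re}\xi=1-\eta$. The pole contributes
$\widetilde\psi(1)\le1$. By \eqref{eq:psi}, \eqref{eq:residue} and
\eqref{eq:line}, the remaining integral is at most
$$
Y^{-\eta}\bigl(C_\varepsilon(dm)^{2\varepsilon}\bigr)^\varphi
\int_\R(1+|\tau|/d^4)^{\eta\varphi}\min\{1,2d^4/|\tau|\}^{\varphi+2}\,d\tau .
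$$
The last integral is $\ll d^43^\varphi\le C^\varphi$. Replacing $\varepsilon$
by $\varepsilon/2$ proves the lemma. \qed

\begin{thebibliography}{99}

\bibitem{AGZ}
E.~B. Abuya, N. Gargava and Y. Zhao,
\emph{Stochastically evolving ellipsoids with symmetries},
arXiv:2606.05105, 2026.

\bibitem{ApostolRes}
T.~M. Apostol, \emph{Resultants of cyclotomic polynomials},
Proc. Amer. Math. Soc. \textbf{24} (1970), 457--462.

\bibitem{ApostolBook}
T.~M. Apostol, \emph{Introduction to Analytic Number Theory}, Springer, 1976.

\bibitem{Berman}
S.~D. Berman, \emph{Semisimple cyclic and Abelian codes. II},
Cybernetics \textbf{3} (1967), 17--23.

\bibitem{BLM}
S. Boucheron, G. Lugosi and P. Massart, \emph{Concentration Inequalities},
Oxford University Press, 2013.

\bibitem{CS}
J.~H. Conway and N.~J.~A. Sloane, \emph{Sphere Packings, Lattices and Groups},
3rd ed., Springer, 1999.

\bibitem{EL}
R. Eldan and J. Lehec,
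\emph{Bounding the norm of a log-concave vector via thin-shell estimates},
in Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2116,
Springer, 2014.

\bibitem{FK}
L. Fukshansky and D. Kogan, \emph{Cyclic and well-rounded lattices},
Mosc. J. Comb. Number Theory \textbf{11} (2022); arXiv:2110.04905.

\bibitem{FS}
L. Fukshansky and X. Sun, \emph{On the geometry of cyclic lattices},
Discrete Comput. Geom. \textbf{52} (2014); arXiv:1406.4470.

\bibitem{GZ}
P. Gaborit and G. Z\'emor,
\emph{On the construction of dense lattices with a given automorphism group},
Ann. Inst. Fourier \textbf{57} (2007); arXiv:math/0605098.

\bibitem{GGS}
N. Gargava, M. Gr\"obner and M. Simkin,
\emph{A cyclotomic gluing construction for lattice sphere packings},
arXiv:2610.12619, 2026.

\bibitem{GV}
N. Gargava and M. Viazovska, \emph{Mean value for random ideal lattices},
arXiv:2411.14973, 2024.

\bibitem{Klartag}
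B. Klartag,
\emph{Lattice packing of spheres in high dimensions using a stochastically
evolving ellipsoid}, Invent. Math. \textbf{244} (2026), 1251--1279.

\bibitem{MW}
C. Mart\'inez-P\'erez and W. Willems,
\emph{Is the class of cyclic codes asymptotically good?},
IEEE Trans. Inform. Theory \textbf{52} (2006), 696--700.

\bibitem{Micciancio}
D. Micciancio,
\emph{Generalized compact knapsacks, cyclic lattices, and efficient one-way
functions}, Comput. Complexity \textbf{16} (2007), 365--411.

\bibitem{MV}
H.~L. Montgomery and R.~C. Vaughan,
\emph{Multiplicative Number Theory I. Classical Theory},
Cambridge University Press, 2007.

\bibitem{PA}
W.~L. da Silva Pinto and C. Alves,
\emph{Finding the minimum norm and center density of cyclic lattices via
nonlinear systems}, arXiv:2111.08084, 2021.

\bibitem{Tate}
J. Tate, \emph{Fourier analysis in number fields and Hecke's zeta-functions},
in Algebraic Number Theory (J.~W.~S. Cassels and A. Fr\"ohlich, eds.),
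Academic Press, 1967, 305--347.

\bibitem{Venkatesh}
A. Venkatesh, \emph{A note on sphere packings in high dimension},
Int. Math. Res. Not. \textbf{2013}, no.~7, 1628--1642.

\end{thebibliography}

\end{document}
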